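\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{D}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\title[An Obata theorem for rough singularities]{An Obata theorem for spaces with rough singularities of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
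Consider a compact space of dimension $n$ with a uniformly elliptic metric, smooth and with $\Ric\geq n-1$ outside an arbitrary closed set of finite $(n-2)$-dimensional measure. Assume that at almost every singular point the tangent spaces are cones of volume density at most one. We prove that the first non-zero eigenvalue of the Laplacian is at least $n$, with equality only for spherical suspensions. This extends the Obata theorem of I.~Mondello to spaces with no stratification and no rate of convergence to the tangent cones. We show that the condition on the tangent spaces is equivalent to the $\RCD(n-1,n)$ condition, and that the theorem fails for singular sets of dimension $n-2$ and infinite measure.
\end{abstract}

\maketitle

\section*{Introduction}

The theorems of Lichnerowicz and Obata state that a closed $n$-manifold with $\Ric\geq n-1$ has first eigenvalue $\lambda_1\geq n$, with equality only for the round sphere. On a singular space, a bound on the regular set is not enough, because negative curvature can concentrate in codimension two. For stratified spaces, I.~Mondello \cite{Mo} showed that it suffices to exclude cone angles larger than $2\pi$: then $\lambda_1\geq n$, with equality exactly for spherical suspensions. Her singular set is a union of smooth strata, and the metric converges at a H\"older rate to a conical model along each of them.

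C.~Ketterer \cite{Ke} proved the same rigidity for $\RCD(n-1,n)$ spaces, and F.~Cavalletti, A.~Mondino and D.~Semola \cite{CMS} made it quantitative. To apply these results one must know that the curvature bound extends across the singular set. J.~Bertrand, C.~Ketterer, I.~Mondello and T.~Richard \cite{BKMR} proved that for stratified spaces this is equivalent to the condition on the angles. For general singular sets, the criteria of S.~Honda \cite{Ho} and of S.~Honda and S.~Sun \cite{HS} assume either gradient bounds across the singular set, or that it has codimension at least four. For $L^\infty$ metrics on closed manifolds, G.~Antonelli and G.~Sz\'ekelyhidi \cite{AS} recently reached every codimension larger than $3-\frac1{n-1}$.

We treat here codimension exactly two, where the singular set can carry curvature. We work with \emph{rough spaces} (Definition \ref{rough}), whose singular set $\Sigma$ is any closed set with $\Hs^{n-2}(\Sigma)<\infty$. They include the admissible stratified spaces of \cite{Mo} and the $L^\infty$ metrics on closed manifolds which are smooth outside such a set. The \emph{angle condition} asks that, at $\Hs^{n-2}$-almost every point of $\Sigma$, every measured tangent space be a metric cone with its Hausdorff measure and with volume density at most one. For a stratified space it says precisely that the cone angles are at most $2\pi$.

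\begin{theorem*}[Singular Obata]
Let $(X^n,g)$ be a rough space with $\Ric_g\geq(n-1)g$ on the regular set, satisfying the angle condition. Then $\lambda_1(X)\geq n$ and $\operatorname{diam}X\leq\pi$. Equality holds in either inequality if and only if $X$ is the spherical suspension of an $\RCD(n-2,n-1)$ space.
\end{theorem*}

The set $\Sigma$ need not be rectifiable, tangent cones need not be unique, and no rate of convergence to them is required. The theorem follows from \cite{Ke} and from the next characterization, whose proof occupies most of the paper.

\begin{theorem*}[Extension of the Ricci bound]
Let $(X^n,g)$ be a rough space with $\Ric_g\geq Kg$ on the regular set, $K\in\R$. Then $X$ is an $\RCD(K,n)$ space if and only if it satisfies the angle condition.
\end{theorem*}

For example, the classical Obata theorem holds for continuous metrics which are smooth outside a closed set of finite $\Hs^{n-2}$ measure. In Section \ref{examples} we show that the bound $\lambda_1\geq n$ fails if the density exceeds one, or if $\Sigma$ is only assumed to have dimension $n-2$. We do not know whether the density bound would suffice without the assumption that the tangent spaces are cones.

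The proof in \cite{Mo} starts from a gradient estimate for eigenfunctions, which depends on the H\"older rate. We replace the Laplacian by a quasilinear operator whose flux $V$ is essentially bounded. The Bochner formula for $V$ can then be integrated against cut-off functions whose Hessians are bounded in $L^1$, which we construct in Section \ref{cutoffs}. It leaves a defect measure on $\Sigma$. In Section \ref{blowup} we show that $V$ becomes parallel after blow-up, because a two-dimensional cone of angle less than $2\pi$ contains no line. This forces the defect to vanish.

\section{Preliminaries}

\begin{D}\label{rough}
Let $(\Omega,g)$ be a connected smooth Riemannian manifold of dimension $n\geq2$, with volume measure $m$. Its metric completion $X=\Omega\sqcup\Sigma$ is a \emph{rough space} if it is compact and:
\begin{itemize}
\item[(i)] $\Hs^{n-2}(\Sigma)<\infty$;
\item[(ii)] there is $C$ such that, for all balls $B$ of radius $r\leq1$ and Lipschitz functions $u$,
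\[
C^{-1}r^n\leq m(B)\leq Cr^n,\qquad \fint_B\Big|u-\fint_Bu\Big|\leq Cr\fint_{B}|\nabla u|;
\]
\item[(iii)] $\Hs^{n-2}$-almost every point of $\Sigma$ has a neighbourhood which is bi-Lipschitz to an open subset of $\R^n$.
\end{itemize}
\end{D}

Since $X$ is geodesic, it is equivalent to require the Poincar\'e inequality with a dilated ball on the right, and it implies the Sobolev inequality on balls with exponent $\kappa=n/(n-1)$; see \cite{HK}. The definition is therefore invariant under bi-Lipschitz changes of $g$. It is satisfied when $X$ is a closed manifold, $\Sigma$ is a closed set satisfying (i), and $g$ is uniformly equivalent to a smooth metric. It is also satisfied by admissible stratified spaces; for (ii) see \cite{BKMR,Ra}.

We write $\sigma$ for the restriction of $\Hs^{n-2}$ to $\Sigma$, and $tB$ for the ball concentric with $B$ and $t$ times as large. By (i) and (ii) there are Lipschitz functions $0\leq\eta_i\leq1$ of bounded energy, vanishing near $\Sigma$ and tending to $1$ on $\Omega$. Taking convex combinations we may assume
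\begin{equation}\label{cap}
\|\nabla\eta_i\|_2\to0.
\end{equation}
Hence $W^{1,2}(X)$ consists of all $u\in W^{1,2}_\loc(\Omega)$ of finite norm, and $C_0^\infty(\Omega)$ is dense in it. We set $\Delta=\dv\nabla$, and $\lambda_1(X)$ is the first non-zero eigenvalue of $-\Delta$.

\subsection*{Tangent cones}
A tangent space at $x$ is a pointed measured Gromov--Hausdorff limit of $(X,r_k^{-1}d,r_k^{-n}m,x)$, with $r_k\to0$. We denote by $C_\alpha$ the flat two-dimensional cone of angle $\alpha$.

\begin{D}
A rough space satisfies the \emph{angle condition} if, for $\sigma$-almost every $x$, every tangent space at $x$ is a metric cone with vertex at the base point, its measure is $\Hs^n$, and its unit ball has at most the Euclidean volume.
\end{D}

For $\R^{n-2}\times C_\alpha$ the last requirement means $\alpha\leq2\pi$. The following form of the cone-splitting principle (compare \cite{CN}) will reduce everything to this case.

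\begin{lemma}\label{split}
Let $T$ be a geodesic metric cone, bi-Lipschitz to $\R^n$. If its set of vertices has positive $\Hs^{n-2}$ measure, then $T=\R^{n-2}\times C_\alpha$ for some $\alpha>0$.
\end{lemma}

\begin{proof}
Fix a vertex $o$ and let $(x,y)=\frac12(d(o,x)^2+d(o,y)^2-d(x,y)^2)$. Identify $x$ with the function $(x,\cdot)$. The pairing extends to a symmetric bilinear form on the span of these functions, and $d(x,y)^2=(x-y,x-y)$. By the law of cosines, the dilation of ratio $t$ about a vertex $q$ is $x\mapsto tx+(1-t)q$. Composing dilations, we see that $T$ is invariant under translation by the span of the vertices. This span is thus a Euclidean subspace of $T$, of dimension at least $n-2$. Taking orthogonal complements gives $T=\R^{n-2}\times C(Z)$.

The complement of the axis $\R^{n-2}$ is a connected $n$-manifold homeomorphic to $Z\times\R^{n-1}$. So $Z$ is a non-degenerate locally connected continuum. By invariance of domain it contains no triod and is not an arc; hence it is a circle. Since $T$ is geodesic, distances less than $\pi$ in $Z$ are realized by arcs, and $C(Z)=C_\alpha$.
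\end{proof}

\subsection*{The RCD condition}
On a rough space, every $u\in W^{1,2}(X)$ with $|\nabla u|\leq1$ is $1$-Lipschitz, since distances are computed in $\Omega$. By \cite{EKS,CMi}, $X$ is then $\RCD(K,n)$ if and only if
\begin{equation}\label{BE}
\frac12\int|\nabla u|^2\Delta\varphi\geq\int\varphi\Big(\langle\nabla u,\nabla\Delta u\rangle+K|\nabla u|^2+\frac{(\Delta u)^2}n\Big)
\end{equation}
for all $u,\varphi$ in the domain of $\Delta$ with $\Delta u\in W^{1,2}(X)$, $\varphi\geq0$ and $\varphi,\Delta\varphi\in L^\infty$. We use two results on these spaces.

\begin{theorem}[\cite{DG}]\label{DG}
If $(X,d,\Hs^n)$ is $\RCD(K,n)$, every tangent space is a metric cone with the measure $\Hs^n$ and with volume density at most one.
\end{theorem}

\begin{theorem}[see \cite{Ke}]\label{Ket}
An $\RCD(n-1,n)$ space, $n\geq2$, has $\lambda_1\geq n$ and diameter at most $\pi$. Either equality holds if and only if the space is the spherical suspension of an $\RCD(n-2,n-1)$ space of diameter at most $\pi$.
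\end{theorem}

\subsection*{A truncated Laplacian}
From now on $X$ is a rough space with $\Ric_g\geq Kg$ on $\Omega$. Fix a smooth concave function $b_0:[0,\infty)\to[0,2]$ with $b_0(t)=t$ on $[0,1]$. For $L>0$ and $0<\eps<1$ let
\[
b(t)=(1-\eps)Lb_0(t/L)+\eps t,\qquad A(\xi)=b(|\xi|)\,\xi/|\xi|.
\]
Then $b$ is concave, $b(t)=t$ for $t\leq L$, and $\eps\leq b'(t)\leq b(t)/t\leq1$. To a bounded $u\in W^{1,2}$ we associate
\[
f=|\nabla u|,\quad V=A(\nabla u),\quad\bar V=V-\eps\nabla u,\quad G=\dv V,\quad\mathcal E(u)=\int b(f)f.
\]
Note that $|\bar V|\leq2L$, $\|V\|_2^2\leq\mathcal E(u)$ and $\|V-\bar V\|_2^2\leq\eps\mathcal E(u)$. The distribution $G$ will always be a bounded function. The equation being uniformly elliptic, $u$ then belongs to $C^1(\Omega)$ and to $W^{2,q}_\loc(\Omega)$ for all finite $q$; see \cite{LU}.

Set $Q=\operatorname{tr}(\nabla V\circ\nabla V)+\Ric(V,V)+|K||V|^2$. Where $f>0$, let $\nu=\nabla u/f$ and $a=b(f)/f$. Let $H'$ be the restriction of $H=\nabla^2u$ to $\nu^\perp$, and $H''$ the component of $H\nu$ in $\nu^\perp$. Then
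\[
\operatorname{tr}(\nabla V\circ\nabla V)=a^2|H'|^2+2ab'(f)|H''|^2+b'(f)^2H(\nu,\nu)^2,
\]
a positivity familiar from the regularity theory of quasilinear equations (compare \cite{CM}). It gives
\begin{equation}\label{Q}
Q\geq|H|^2\ \text{ on }\{f\leq L\},\qquad Q\geq|\bar V|^2\frac{|H'|^2}{f^2},\qquad Q\geq\big|\nabla|\bar V|\big|^2 .
\end{equation}
We test the Bochner formula $\dv(\nabla_VV-GV)=\operatorname{tr}(\nabla V\circ\nabla V)+\Ric(V,V)-G^2$ with $\varphi\in C_0^\infty(\Omega)$ and integrate by parts twice:
\begin{equation}\label{Boch}
\int\varphi Q=\int\Big(\varphi(G^2+|K||V|^2)+2G\langle V,\nabla\varphi\rangle+\nabla^2\varphi(\bar V,\bar V)\Big)+R.
\end{equation}
The remainder comes from replacing $V$ by $\bar V$, and $|R|\leq2\sqrt\eps\,\|\nabla^2\varphi\|_\infty\mathcal E(u)$.

Finally, we fix a smooth $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$.

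\section{Cut-off functions with integrable Hessian}\label{cutoffs}

A \emph{bump function} for a ball $B$ is a smooth $\psi:\Omega\to[0,1]$ equal to $1$ on $B$ and to $0$ outside $2B$. We put
\[
e(\psi)=|\nabla^2\psi|+|\nabla\psi|^2,\qquad p=9/8.
\]
The angle condition is not used in this section. Constants $C$ depend only on $X$ and $K$, and in particular not on $L$ or $\eps$.

\begin{theorem}\label{cut}
There are $\zeta^{(l)}\in C_0^\infty(\Omega)$, $l\geq2$, with values in $[0,1]$ and equal to $1$ outside the $C2^{-l}$-neighbourhood of $\Sigma$, such that:
\begin{itemize}
\item[(i)] $\limsup_l\int_Fe(\zeta^{(l)})\leq C\sigma(F)$ for every compact $F\subset X$;
\item[(ii)] for each $l$, every ball $B$ of radius $r\leq1$ has a bump function with
\[
r^{2p-2}\int_{\supp\zeta^{(l)}}e(\psi)^p\leq C\big(r^{n-2}+\sigma(50B)+2^{-l}\big).
\]
\end{itemize}
\end{theorem}

We need three lemmas on the truncated Laplacian. The first is De Giorgi's lemma, with constants independent of $L$ and $\eps$.

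\begin{lemma}\label{DeG}
For each $\tau\in(0,1)$ there is $\vartheta>0$ with the following property. Let $B$ have radius $\rho\leq1$. If $u\leq M$ on $B$, $G\geq-b(M/\rho)/\rho$ on $B\cap\{u>0\}$, and $\fint_Bu_+\leq\vartheta M$, then $u\leq\tau M$ on $\frac12B$.
\end{lemma}

\begin{proof}
For $0\leq\phi\leq1$ and $t>0$ we have
\[
\phi\,b(f)t\leq\tfrac14\phi^2b(f)f+4b(t)t,\qquad fb(t)\leq b(f)f+b(t)t.
\]
The second inequality is monotonicity. The first is clear if $4t\leq\phi f$, and otherwise $\phi b(f)\leq b(\phi f)\leq4b(t)$ by concavity.

Let $\phi$ be a Lipschitz cut-off vanishing outside $B$, and let $t\geq M\max(\Lip\phi,1/\rho)$. For $k\geq0$ set $w=(u-k)_+$ and $E=\{\phi w>0\}$. Testing the equation with $\phi^2w$ and using the first inequality gives $\int_E\phi^2b(f)f\leq18\,b(t)t\,m(E)$. The second then gives $\int|\nabla(\phi^2w)|\leq21\,t\,m(E)$.

Let $k_i=\tau M(1-2^{-i-1})$, $B_i=\frac12(1+2^{-i})B$ and $y_i=m(B_i\cap\{u>k_i\})/m(B)$. The Sobolev inequality yields $y_{i+1}\leq(C4^i/\tau)^\kappa y_i^\kappa$. As $y_0\leq2\vartheta/\tau$, we get $y_i\to0$ if $\vartheta$ is small.
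\end{proof}

\begin{lemma}\label{core}
There is $\lambda$ such that, for all $L,\eps$ and every ball $D$ of radius $s\leq1$, some $u\in W^{1,2}(X)$ satisfies $0\leq u\leq1$, $u=1$ on $\frac54D$, $u=0$ outside $\frac74D$, and $|G|\leq\lambda s^{-2}$.
\end{lemma}

\begin{proof}
Let $h$ be the indicator of $\frac32D$ and let $u$ minimize $\int_X\big(\int_0^fb+\lambda s^{-2}|u-h|\big)$. By truncation $0\leq u\leq1$. The first variation gives $|G|\leq\lambda s^{-2}$, and $G=\lambda s^{-2}\operatorname{sign}(u-h)$ where $u\neq h$.

Let $y\notin\frac74D$. We show by induction that $u\leq M_k=16^{-k}$ on $B=B(y,4^{-k-1}s)$. Assume this for $k$. Since $h=0$ on $B$ and $b(f)^2\leq b(f)f$, testing with $\phi^2u$ gives $\lambda s^{-2}\int\phi^2u\leq\int u^2|\nabla\phi|^2$ for cut-offs $\phi$ in $B$. Hence $\fint_{\frac12B}u\leq CM_k/\lambda$. If $\lambda$ is large, Lemma \ref{DeG} gives $u\leq M_k/16$ on $\frac14B$, which is the next case. Thus $u=0$ almost everywhere outside $\frac74D$. The same argument applies to $1-u$ at points of $\frac54D$.
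\end{proof}

\begin{lemma}\label{osc}
There is $M_0\geq2$ with the following property. Let $B$ have radius $\rho\leq1$, with $|G|\leq L/\rho$ on $B$. Assume that some $\gamma\in W^{1,2}(B)$, $0\leq\gamma\leq1$, equals $1$ on $\{f>L\}$ and satisfies $\fint_B(\gamma+\rho|\nabla\gamma|)\leq M_0^{-2}$. If $\osc_Bu\leq M_0L\rho$, then $\osc_{\frac14B}u\leq M_0L\rho/4$.
\end{lemma}

\begin{proof}
We may assume $0\leq u\leq M=M_0L\rho$ on $B$. Test the equation with $\gamma\phi^2u$, where $\phi$ is a $2/\rho$-Lipschitz cut-off between $\frac12B$ and $B$. Since $\nabla\gamma=0$ on $\{f>L\}$ and $b(f)^2\leq b(f)f$, we obtain
\[
\fint_B\gamma\phi^2b(f)f\leq CM_0^2L^2\fint_B(\gamma+\rho|\nabla\gamma|)\leq CL^2.
\]
Therefore $\fint_{\frac12B}f\leq CL$. If $\bar u$ is the mean of $u$ on $\frac12B$, the Poincar\'e inequality gives $\fint_{\frac12B}|u-\bar u|\leq CM/M_0$. For $M_0$ large we apply Lemma \ref{DeG} on $\frac12B$ to $\pm(u-\bar u)$, with $\tau=1/8$.
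\end{proof}

We combine bump functions $\psi_i$ in two ways. By the Cauchy--Schwarz inequality,
\begin{equation}\label{union}
\zeta=\beta\Big(\sum\psi_i^2\Big)\quad\text{satisfies}\quad e(\zeta)\leq C\sum e(\psi_i).
\end{equation}
Next, let $\{y_i\}$ be a maximal $\rho$-separated set, $\psi_i$ a bump function for $B(y_i,\rho)$, and $\phi$ a function with $\rho\Lip\phi\leq\theta\leq1$. The supports of the $\psi_i$ have bounded overlap, so
\begin{equation}\label{pou}
\varphi=\frac{\sum\phi(y_i)\psi_i}{\sum\psi_i}\quad\text{satisfies}\quad|\varphi-\phi|\leq2\theta,\quad e(\varphi)^p\leq C\theta^p\sum e(\psi_i)^p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{cut}]
\emph{Step 1}. We choose a cover of $\Sigma$. For each $k$ fix a maximal $2^{-k}$-separated set, and call the balls of radius $2^{1-k}$ around its points balls of generation $k$. Every ball of radius $2^{-k}$ lies in one of them. Consider finite covers of $\Sigma$ by balls $B_j=B(x_j,r_j)$ of generations at least $l$. Among those for which $\sum r_j^{n-2}$ is within $2^{-l}$ of its infimum, take one with the fewest balls. For $B=B(x,r)$ set
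\[
I(B)=\{j:r_j\leq10r,\ d(x,x_j)\leq30r\},\qquad N(B)=\sum_{j\in I(B)}r_j^{n-2}.
\]
The balls contained in a compact set $F$ may be replaced by a fine cover of $\Sigma\cap F$. Hence
\begin{equation}\label{pack1}
\sum_{B_j\subset F}r_j^{n-2}\leq C\sigma(F)+2^{-l}.
\end{equation}
If $B_j$ has generation $k\geq l+8$, the balls indexed by $I(2B_j)$ lie in $80B_j$, hence in one ball of generation $k-8$. Minimality then gives $N(2B_j)\leq Cr_j^{n-2}$. For the first eight generations, the sets $I(2B_j)$ have bounded overlap. So for every set $J$ of indices
\begin{equation}\label{pack2}
\sum_{j\in J}N(2B_j)\leq C\sum\Big\{r_i^{n-2}:i\in\bigcup_{j\in J}I(2B_j)\Big\}.
\end{equation}

\emph{Step 2}. Let $Z_r=\bigcup_jB(x_j,r_j+\min(r_j,10r))$. These open sets increase with $r$ and lie in $\bigcup2B_j$. We claim that there are $\Lambda$ large and $\delta$ small, independent of $l$, such that every ball $B=B(x,r)$, $r\leq1$, has a bump function with
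\begin{equation}\label{claim}
r^{2p-2}\int_{X\setminus Z_r}e(\psi)^p\leq\Lambda\big(r^{n-2}+N(B)/\delta\big).
\end{equation}
For such bump functions $\psi_j$ of the balls $2B_j$, H\"older's inequality gives
\begin{equation}\label{L1}
\sum_{j\in J}\int_{X\setminus Z_{2r_j}}e(\psi_j)\leq C\Lambda\delta^{-1/p}\sum_{j\in J}N(2B_j).
\end{equation}
The claim implies the theorem. Indeed $\zeta^{(l)}=\beta(\sum\psi_j^2)$ vanishes on $\bigcup2B_j$. Then (i) follows from \eqref{union}, \eqref{L1}, \eqref{pack2} and \eqref{pack1}, and (ii) from \eqref{claim} and \eqref{pack1}.

Call $B$ \emph{hidden} if $r_j>10r$ and $d(x,x_j)<r_j+8r$ for some $j$. Then $2B\subset Z_r$ and \eqref{claim} is trivial. If $10r<\min r_j$ and $B$ is not hidden, then $8B\subset\Omega$. In this case \cite[Theorem 6.33]{CC} gives a bump function with $r|\nabla\psi|+r^2|\Delta\psi|\leq C$, and \eqref{claim} follows from the Bochner formula.

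We now assume the claim for all radii at most $r/2$ and prove it for $r$. It suffices to find, for every ball $D$ of radius $s\leq r/2$, a bump function with
\begin{equation}\label{weak}
s^{2p-2}\int_{X\setminus Z_s}e(\psi)^p\leq C\Lambda^{3/8}\big(s^{n-2}+\Lambda N(D)/\delta\big),
\end{equation}
where $C$ is independent of $\Lambda$ and $\delta$, as are all constants in the rest of the proof. Indeed, apply \eqref{pou} with $\theta=\Lambda^{-1/2}$ and $\rho=\theta r/2$ to a $2/r$-Lipschitz cut-off between $\frac54B$ and $\frac74B$. Only the balls $D_i=B(y_i,\rho)$ centred in $3B$ contribute, and for these $\sum\rho^{n-2}\leq C\Lambda r^{n-2}$ and $\sum N(D_i)\leq CN(B)$. We obtain \eqref{claim} with an additional factor $C\theta^{2-p}\Lambda^{3/8}=C\Lambda^{-1/16}$, which is less than $1$ for $\Lambda$ large.

If $D$ is hidden, \eqref{weak} is trivial. If $N(D)\geq\delta s^{n-2}$, it follows from the induction hypothesis. We consider the remaining case, and rescale so that $s=1$. Thus $N(D)<\delta$.

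\emph{Step 3}. We construct a function whose Hessian is controlled outside a few small balls. For $\delta$ small, $r_j\leq1/100$ for all $j\in I(D)$; if $n=2$ there is no such $j$. Let $J$ be the set of $j\in I(D)$ such that $2B_j$ meets $3D$. Then $I(2B_j)\subset I(D)$ for $j\in J$. As $D$ is not hidden, $Z_{1/2}\cap3D\subset\bigcup_J2B_j$. Let $\zeta=\beta(\sum_J\psi_j^2)$, with $\psi_j$ given by the induction hypothesis. By \eqref{union}, \eqref{L1} and \eqref{pack2},
\[
m(\{\zeta<1\})+\int_{3D}e(\zeta)\leq C\Lambda\delta^{1-1/p}\leq\Lambda^{-2},
\]
where the last inequality fixes $\delta$ in terms of $\Lambda$.

Take $u$ from Lemma \ref{core}, with $L=\Lambda\geq\lambda$. Then $\mathcal E(u)=-\int Gu\leq C$. Since $V=0$ outside $\frac74D$ and $\zeta$ vanishes near $\Sigma\cap3D$, we may use $\varphi=\zeta$ in \eqref{Boch}. For $\eps$ small enough we get
\begin{equation}\label{hess}
\int_{\{f\leq\Lambda\}}\zeta|\nabla^2u|^2\leq C.
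\end{equation}
The function $\gamma=1-\zeta\beta(f/\Lambda)$ is continuous on $3D$ and equals $1$ where $f>\Lambda$. The last three estimates give
\begin{equation}\label{gamma}
\int_{3D}\big(\gamma+|\nabla\gamma|^2\big)\leq C\Lambda^{-2}.
\end{equation}

Let $\mathcal B$ be the compact set of points of the closure of $\frac74D$ where $\gamma\geq\frac12$. For $y\in\mathcal B$, call a radius $\rho=4^{-k}\leq1$ \emph{bad} if
\[
\rho^2\fint_{B(y,\rho)}|\nabla\gamma|^2>\eta^2\rho^{1/2}.
\]
If no radius in $[\rho,1]$ is bad, summing the Poincar\'e inequality over the scales gives
\[
\fint_{B(y,\rho)}(\gamma+\rho|\nabla\gamma|)\leq C(\eta+\Lambda^{-2})\leq M_0^{-2},
\]
for a fixed small $\eta$ and $\Lambda$ large. Since $\gamma(y)\geq\frac12$, there is a largest bad radius $\rho_y$. By \eqref{gamma}, $\rho_y\leq10^{-3}$ if $\Lambda$ is large. Starting from $\osc u\leq1$, Lemma \ref{osc} gives $\osc_{B(y,\rho)}u\leq M_0\Lambda\rho$ for all $\rho=4^{-k}\geq\rho_y$.

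Choose finitely many disjoint balls $B(y_i,\rho_i)$, $\rho_i=\rho_{y_i}$, such that the balls $D_i=B(y_i,3\rho_i)$ cover $\mathcal B$. Order them by increasing radius and put $\omega_i=\min(1,\Lambda\rho_i)$. Then $\osc_{2D_i}u\leq C\omega_i$. By \eqref{gamma} and disjointness, for each $\rho$,
\begin{equation}\label{count}
\sum_{\rho_i=\rho}\rho^{n-2}\leq C\Lambda^{-2}\rho^{-1/2},\qquad\sum_{\rho_i=\rho}N(D_i)\leq CN(D).
\end{equation}
At a point of $\mathcal G=\Omega\setminus\bigcup D_i$, either $u$ vanishes nearby, or $f\leq\Lambda$ and $\zeta\geq\frac12$. So \eqref{hess} and the energy bound give
\begin{equation}\label{good}
\int_{\mathcal G}e(u)^p\leq C\Lambda^{2p-2}=C\Lambda^{1/4}.
\end{equation}

\emph{Step 4}. We modify $u$ on the balls $D_i$. Let now $\psi_i$ be a bump function for $D_i$ satisfying \eqref{claim}, and $c_i$ a value of $u$ on $D_i$. Define
\[
w_0=u,\qquad w_i=(1-\psi_i)w_{i-1}+\psi_ic_i,
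\]
and let $w$ be the last of these functions. By convexity $|w_i-u|\leq C\omega_i$, so $|c_i-w_{i-1}|\leq C\omega_i$ on $2D_i$. Moreover $w_i$ is constant on $D_i$. Differentiating the recursion, we find
\begin{align*}
|\nabla w|&\leq f1_{\mathcal G}+C\sum\omega_i|\nabla\psi_i|,\\
|\nabla^2w|&\leq\Big(|\nabla^2u|+2f\sum|\nabla\psi_i|\Big)1_{\mathcal G}+C\sum\omega_i|\nabla^2\psi_i|+C\sum_{i'<i}\omega_{i'}|\nabla\psi_{i'}||\nabla\psi_i|.
\end{align*}
A given point lies in at most $C$ balls $2D_i$ of each radius. Among the balls containing it, $\sum\omega_i$ and the row and column sums of the matrix $(\sqrt{\omega_{i'}/\omega_i})_{i'<i}$ are therefore at most $C\log\Lambda$. On $\mathcal G$ we bound $f|\nabla\psi_i|$ by $f^2+|\nabla\psi_i|^2$ if $\omega_i=1$, and by $\omega_i(\rho_i^{-2}+|\nabla\psi_i|^2)$ otherwise. With the Cauchy--Schwarz inequality this gives
\[
e(w)\leq C\log\Lambda\,\Big(e(u)1_{\mathcal G}+\sum_\rho F_\rho\Big),\qquad F_\rho=\min(1,\Lambda\rho)\sum_{\rho_i=\rho}\big(e(\psi_i)+\rho^{-2}1_{2D_i}\big).
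\]
By \eqref{claim} and \eqref{count},
\[
\int_{X\setminus Z_1}F_\rho^p\leq C\Lambda\min(1,\Lambda\rho)^p\rho^{-1/4}\big(\Lambda^{-2}\rho^{-1/2}+N(D)/\delta\big).
\]
Both terms are largest at $\rho=1/\Lambda$ and decay geometrically on either side. Summing the $L^p$ norms over $\rho=4^{-k}$ and using \eqref{good}, we get
\[
\int_{X\setminus Z_1}e(w)^p\leq C(\log\Lambda)^p\Lambda^{1/4}\big(1+\Lambda N(D)/\delta\big).
\]
Finally $0\leq w\leq1$, $w=1$ on $\frac98D$ and $w=0$ outside $\frac{15}8D$. Since $X\setminus Z_1$ is compact in $\Omega$, a mollification of $w$ is a bump function satisfying \eqref{weak}.
\end{proof}

\section{A rigidity result on tangent cones}\label{blowup}

In this section $x\in\Sigma$ has a neighbourhood bi-Lipschitz to an open subset of $\R^n$, and $\sigma(B(x,r))=O(r^{n-2})$. We assume that the metrics $g_k=r_k^{-2}g$, with volume measures $m_k$, converge at $x$ to $T=\R^{n-2}\times C_\alpha$ with its Hausdorff measure, and that $\alpha\leq2\pi$. We write $T=\R^\ell\times Y$, where $Y$ is a point if $\alpha=2\pi$, and $Y=C_\alpha$ otherwise. A \emph{flat ball} is a small Euclidean ball of $T$ away from the axis.

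By dilating the chart and passing to a subsequence, we regard the $g_k$ as measurable metrics on an exhaustion of $T$, uniformly equivalent to the metric of $T$. Their distances converge locally uniformly, and $m_k\rightharpoonup\Hs^n$. Norms, derivatives and integrals of objects with index $k$ refer to $g_k$. Covariant derivatives are taken in the smooth structure of $\Omega$, and convergence in measure is local.

Let $\zeta_k=\zeta^{(l_k)}$. By Theorem \ref{cut}, if $l_k$ grows fast enough, which we assume, then:
\begin{itemize}
\item $e(\zeta_k)$ is bounded in $L^1_\loc$ and $m_k(\{\zeta_k\neq1\})\to0$, so that $\nabla\zeta_k\to0$ in $L^q_\loc$ for $q<2$;
\item balls of a fixed radius in a bounded region have bump functions $\psi$ with $e(\psi)$ uniformly bounded in $L^p(\supp\zeta_k)$.
\end{itemize}

\begin{theorem}\label{rigid}
Let $u_k$ be smooth on $\Omega$, and define $\bar V_k$, $Q_k$ with a fixed $L$ and any $\eps_k$. Assume $\zeta_kQ_k\to0$ in $L^1_\loc$. Let $\varphi_k$ be smooth on $\Omega$ and supported in a fixed ball, with $e(\varphi_k)$ bounded in $L^p(\supp\zeta_k)$. Then
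\[
\int\zeta_k\nabla^2\varphi_k(\bar V_k,\bar V_k)\,dm_k\to0.
\]
\end{theorem}

Call a sequence of vector fields $Z_k$ \emph{solenoidal} if it is uniformly bounded and $\dv Z_k\to0$ in $L^1_\loc$. We write $Z_k\rightharpoonup Z$ if $Z_km_k\rightharpoonup Z\Hs^n$. In that case $\dv Z=0$, and an integration by parts shows that
\begin{equation}\label{divcurl}
dh_k(Z_k)\,m_k\rightharpoonup dh(Z)\,\Hs^n
\end{equation}
whenever the $h_k$ are uniformly Lipschitz and converge uniformly to $h$.

A \emph{coordinate} is an affine function $h$ with $|\nabla h|=1$, either on a flat ball $U$, or on any ball $U\subset T$ if it only depends on the factor $\R^\ell$. An \emph{approximation} of $h$ is a sequence $h_k$, $1$-Lipschitz for $g_k$, converging uniformly to $h$. An example is $h_k=\inf_{y\in U}(h(y)+d_{g_k}(y,\cdot))$.

\begin{lemma}\label{frame}
If $h_k,h_k'$ approximate coordinates $h,h'$, then $\langle\nabla h_k,\nabla h'_k\rangle\to\langle\nabla h,\nabla h'\rangle$ in measure. Moreover there are fields $\Xi_k$ with $|\Xi_k|\leq1$, $\dv\Xi_k\to0$ in $L^1(U)$, and $\Xi_k-\nabla h_k\to0$ in measure.
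\end{lemma}

\begin{proof}
On a flat ball, complete $h=h^1$ to orthonormal coordinates, with approximations $h_k^i$. Write $dh_k^1\wedge\dots\wedge dh_k^n=J_k\,dm_k$. Then $|J_k|\leq1$, and $J_km_k\rightharpoonup\Hs^n$ by the weak continuity of Jacobians. Since also $m_k\rightharpoonup\Hs^n$, we get $J_k\to1$ in measure. So the Gram matrix of the $\nabla h_k^i$ tends to the identity in measure. The cofactor fields $\Xi_k^i$, dual to $\pm\bigwedge_{j\neq i}dh_k^j$, are divergence free and have norm at most $1$, and $\Xi^i_k-\nabla h_k^i\to0$ in measure. If $\nabla h'=\sum c_i\nabla h^i$, then \eqref{divcurl} shows that $dh_k'(\sum c_i\Xi_k^i)$ tends weakly to $1$. Hence $\nabla h_k'-\sum c_i\nabla h_k^i\to0$ in measure.

It remains to construct $\Xi_k$ when $U$ is not a flat ball. Take finitely many Lipschitz $\phi_a\geq0$ supported in flat balls, with $\phi=\sum\phi_a\leq1$ and $\int_U(1-\phi+|\nabla\phi|)$ as small as we wish. This is possible since the axis has codimension two. If $\Xi_{k,a}$ are the local fields, the divergence of $\sum\phi_a\Xi_{k,a}$ is $d\phi(\nabla h_k)+o(1)$ in $L^1(U)$. A diagonal argument concludes.
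\end{proof}

\begin{lemma}\label{parallel}
Let $h_k$ approximate a coordinate on $U$. There are uniformly bounded fields $W_k$, supported in $\supp\zeta_k$, such that $W_k-\nabla h_k\to0$ in measure and $\nabla W_k\to0$ in $L^q_\loc(U)$ for all $q<2$.
\end{lemma}

\begin{proof}
Solve $\dv A(\nabla v_k)=0$ with $v_k-h_k\in W_0^{1,2}(U)$, taking $L=3$. By minimality, $v_k$ and $\mathcal E(v_k)$ are bounded independently of $k$ and $\eps$. Hence
\[
\int_U\langle A(\nabla v_k)-\Xi_k,\nabla v_k-\nabla h_k\rangle\to0.
\]
Let $t=|\nabla v_k-\nabla h_k|$. The map $A$ is monotone and is the identity on the ball of radius $3$, so the integrand is at least $t(\min(t,2)-|\Xi_k-\nabla h_k|)$. Since $|\Xi_k-\nabla h_k|$ is at most $2$ and tends to $0$ in measure, $t\to0$ in measure.

Use \eqref{Boch} with $\varphi=\zeta_k\psi$, where $\psi$ is a bump function supported in $U$. If $\eps$ is small enough, depending on $k$, it shows that $\zeta_k|\nabla^2v_k|^21_{\{|\nabla v_k|\leq3\}}$ is bounded in $L^1_\loc(U)$. Set
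\[
\omega_k=\zeta_k\beta(|\nabla v_k|/3),\qquad W_k=\omega_k\nabla v_k.
\]
Then $\nabla\omega_k$ and $\nabla W_k$ are bounded in $L^2_\loc$, and $\omega_k=1$ outside a set whose measure tends to $0$. It remains to prove that $\nabla^2v_k\to0$ in measure.

We use the truncation argument of \cite{BM}. On a flat ball, complete $h=h^1$ to orthonormal coordinates and construct $v^i_k,\omega_k^i$ for each of them. Let $\omega$ be the product of the $\omega_k^i$ and of a fixed cut-off. Near $\supp\omega$ the function $v=v^i_k\pm v^j_k$ is harmonic, so $\Delta|\nabla v|^2\geq-C$ there. For a constant $c$, $y=|\nabla v|^2-c$ tends to $0$ in measure. Testing with $\omega^2\min((y+\tau)_+,2\tau)$ gives, for every $\tau>0$,
\[
\int_{\{|y|<\tau\}}\omega^2|\nabla y|^2\leq2\tau\int\big(2\omega|\nabla\omega||\nabla y|+C\omega^2\big)\leq C\tau.
\]
Therefore $\nabla\langle\nabla v_k^i,\nabla v_k^j\rangle\to0$ in measure. The Koszul formula expresses $\nabla^2v_k^1(\nabla v_k^i,\nabla v_k^j)$ through these gradients, and the frame $\nabla v^i_k$ is asymptotically orthonormal. This proves the assertion.
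\end{proof}

By a diagonal argument, each unit vector $e\in\R^\ell$ gives such a sequence $W_k^e$ on an exhaustion of $T$.

\begin{proof}[Proof of Theorem \ref{rigid}]
We pass to subsequences freely. By \eqref{Q}, the gradient of $\zeta_k|\bar V_k|$ tends to $0$ in $L^1_\loc$, so $|\bar V_k|$ converges in measure to a constant $c$. If $c=0$, H\"older's inequality concludes. Assume $c>0$ and let $\chi_k=\zeta_k(1-\beta(|\bar V_k|/c))$. By \eqref{Q},
\begin{equation}\label{flat}
(1-\chi_k)+|\nabla\chi_k|+\chi_k|H_k'|/f_k\to0\quad\text{in }L^1_\loc.
\end{equation}
In particular $\chi_k\nu_k$ is solenoidal, since $\dv\nu_k=\operatorname{tr}H_k'/f_k$.

\emph{Step 1}. We pass to the limit in the level sets. Fix a ball $B\subset T$ and a median $t_k$ of $u_k$ on $B$. Let $w_k$ be a smooth non-decreasing function of $u_k$, with values in $[0,1]$, such that $w_k-1_{\{u_k>t_k\}}\to0$ in $L^1_\loc$. For any cut-off $\phi$,
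\[
\int\phi\chi_k|\nabla w_k|=-\int w_k\dv(\phi\chi_k\nu_k)
\]
is bounded. So $\chi_kw_k$ is bounded in $W^{1,1}_\loc$, and $w_k\to1_E$ in $L^1_\loc$ for some $E\subset T$. The set $E$ contains half the volume of $B$, because $\bar V_k=0$ almost everywhere on $\{u_k=t_k\}$ and $c>0$.

\emph{Step 2}. We calibrate $E$ in several ways; the fields we use are analogues of the entropies of \cite{DKMO}. Let $F$ be one of the following factors of $T$: the whole of $T$, a line $\R e\subset\R^\ell$, or $Y$. Let $P$ be the projection onto its tangent space, and define $P_k$ respectively as
\[
\mathrm{Id},\qquad W_k^e\otimes W_k^e,\qquad\mathrm{Id}-\sum_{i\leq\ell}W_k^{e_i}\otimes W_k^{e_i}.
\]
Consider the norm $\Phi_k(\xi)=(\tau^2|\xi|^2+|P_k\xi|^2)^{1/2}$ and the field $Z_k=\chi_k\nabla_\xi\Phi_k(\nu_k)$. By homogeneity $\nabla^2_\xi\Phi_k(\nu_k)\nu_k=0$, so only the block $H'_k$ of the Hessian enters the divergence:
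\[
|\dv Z_k|\leq C|\nabla\chi_k|+C_\tau\chi_k\big(|H_k'|/f_k+|\nabla P_k|\big).
\]
By \eqref{flat} and Lemma \ref{parallel}, $Z_k$ is solenoidal if $\tau=\tau_k\to0$ slowly enough. Let $Z_k\rightharpoonup Z$. For every coordinate $h$ we have $dh_k(Z_k)\leq\Phi_k(\nabla h_k)$, which tends to $|P\nabla h|$ in measure. By \eqref{divcurl}, $Z$ is tangent to $F$ and $|Z|\leq1$.

On a flat ball, let $\theta=\sum\theta^i\nabla h^i$ be a smooth field with $\sup|\theta|<1$, where the $h^i$ are orthonormal coordinates along $F$. Let $W_k^i$ be given by Lemma \ref{parallel}; by \eqref{divcurl}, $W^i_k\rightharpoonup\nabla h^i$. Set $\theta_k=P_k\pi(\sum\theta^iW_k^i)$, where $\pi$ is the retraction onto the unit ball. It acts trivially outside a set whose measure tends to $0$. Hence $\theta_k-\sum\theta^iW_k^i$ and $\dv\theta_k-\sum d\theta^i(W_k^i)$ tend to $0$ in $L^1_\loc$. Moreover
\[
\langle Z_k-\chi_k\theta_k,\nu_k\rangle\geq\chi_k\big(\Phi_k(\nu_k)-|P_k\nu_k|\big)\geq0.
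\]
Thus $\int w_k\dv(\phi(Z_k-\chi_k\theta_k))\leq0$ for test functions $\phi\geq0$, and in the limit
\begin{equation}\label{calib}
\int_E\big(d\phi(Z)-\dv(\phi\theta)\big)\leq0.
\end{equation}
By a partition of unity, this holds for all $\phi\geq0$ supported away from the axis and all smooth $\theta$ tangent to $F$ with $|\theta|\leq1$. Only derivatives along $F$ occur in \eqref{calib} and in $\dv Z=0$. By Fubini's theorem, on almost every slice parallel to $F$ we have, away from the axis,
\begin{equation}\label{slice}
|Z|\leq1,\qquad\dv Z=0,\qquad\dv(1_EZ)\geq|D1_E|.
\end{equation}

\emph{Step 3}. We show that $E$ is a half-space. Suppose first $\alpha<2\pi$ and take $F=Y$. As $Z$ is bounded, \eqref{slice} extends across the vertex. Almost every slice of $E$ is thus calibrated, and minimizes perimeter in $C_\alpha$. Away from the vertex its boundary consists of disjoint geodesics. If it is not empty, it contains a complete geodesic or two rays from the vertex. This curve minimizes length between any two of its points: otherwise an arc of it and a shorter arc would bound a region modulo $2$, and the symmetric difference with that region would have less perimeter. But $C_\alpha$ contains no line. So almost every slice is empty or full, and $E=E'\times Y$ with $E'\subset\R^\ell$. If $\ell=0$ this contradicts Step 1, and the case $c>0$ does not occur. For $\alpha=2\pi$ we simply put $E'=E$.

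Now take $F=\R e$. By \eqref{slice}, $1_{E'}$ is monotone on almost every line parallel to $e$, and this holds for every $e$. Looking at the lines parallel to the segment between two density points of $E'$, we see that the density points of $E'$ form a convex set. So do those of its complement. Hence $E=\{z\cdot e_0>t\}$ for a unit vector $e_0$, where $z$ is the variable in $\R^\ell$.

\emph{Step 4}. Apply the previous steps to a countable basis of balls $B$. The resulting half-spaces are nested, being limits of superlevel sets of the same functions. So they have the same normal $e_0$, and their heights $t$ are dense in $\R$. Take $F=T$, for which $\chi_k\nu_k\rightharpoonup Z$, and $\theta=e_0$. By continuity \eqref{calib} holds for every height $t$. Integrating in $t$ and using $\dv Z=0$, we find $\int\phi\,\langle Z,e_0\rangle\geq\int\phi$. Hence $Z=e_0$.

Write $W_k=W_k^{e_0}$. By \eqref{divcurl}, $\langle\chi_k\nu_k,W_k\rangle$ tends weakly to $1$, so $\bar V_k-cW_k\to0$ in measure. Since $\nabla^2\varphi_k$ is bounded in $L^p(\supp\zeta_k)$, the integral in the statement equals, up to $o(1)$,
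\[
c^2\int\nabla^2\varphi_k(W_k,W_k)=-c^2\int\big\langle\nabla\varphi_k,\nabla_{W_k}W_k+(\dv W_k)W_k\big\rangle.
\]
This tends to $0$ by Lemma \ref{parallel}, because $\nabla\varphi_k$ is bounded in $L^{2p}(\supp\zeta_k)$ and $2p>2$.
\end{proof}

\section{Obata singular theorem}

\begin{theorem}[Extension of the Ricci bound]\label{main}
Let $(X^n,g)$ be a rough space with $\Ric_g\geq Kg$ on $\Omega$. Then $(X,d,m)$ is $\RCD(K,n)$ if and only if it satisfies the angle condition.
\end{theorem}

Before proving it we draw the consequences. With Theorem \ref{Ket} it gives at once:

\begin{theorem}[Singular Obata theorem]\label{obata}
Let $(X^n,g)$ be a rough space with $\Ric_g\geq(n-1)g$ on $\Omega$, satisfying the angle condition. Then $\lambda_1(X)\geq n$, $\operatorname{diam}X\leq\pi$, and the following are equivalent:
\begin{itemize}
\item[(i)] $\lambda_1(X)=n$;
\item[(ii)] $\operatorname{diam}X=\pi$;
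\item[(iii)] $X$ is the spherical suspension of an $\RCD(n-2,n-1)$ space $\hat X$ of diameter at most $\pi$.
\end{itemize}
\end{theorem}

The space $\hat X$ is the cross-section of the tangent cone at a pole. If $X$ is an admissible stratified space, so is this cross-section, and we recover the theorem of \cite{Mo}. If $g$ is a continuous metric on a manifold, all tangent spaces are Euclidean, and we obtain:

\begin{cor}\label{cont}
Let $g$ be a continuous metric on a closed connected manifold $M^n$. Assume that $g$ is smooth, with $\Ric_g\geq(n-1)g$, outside a closed set of finite $\Hs^{n-2}$ measure. Then $\lambda_1\geq n$, with equality if and only if $(M,d_g)$ is isometric to the round sphere.
\end{cor}

\begin{proof}[Proof of Theorem \ref{main}]
Since $m=\Hs^n$, the angle condition is necessary by Theorem \ref{DG}. Assume that it holds. By density, it is enough to prove \eqref{BE} when $u-\Delta u=h\in C_0^\infty(\Omega)$. Then $u$ is bounded, and smooth on $\Omega$.

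\emph{Step 1}. We define the defect measure. Let $v=v_{L,\eps}$ be the solution of $v-\dv A(\nabla v)=h$ obtained by minimization. In Steps 1 to 3, the symbols $f,V,\bar V,G,Q$ refer to $v$. The function $v$ is smooth on $\Omega$, and $|v|\leq\|h\|_\infty$ by truncation. So $|G|$ and $\mathcal E(v)=-\int Gv$ are bounded by a constant $C_h$ independent of $L$ and $\eps$.

Fix $L$. Along a sequence $\eps\to0$, the tensors $\bar V\otimes\bar V$ converge weakly to a bounded tensor $M$. By \eqref{Boch} we may also assume that $Qm$ converges on $\Omega$ to a Radon measure $\mathsf q$, which we extend by zero to $\Sigma$. By Theorem \ref{cut}, along a sequence $l\to\infty$,
\[
\langle\nabla^2\zeta^{(l)},M\rangle\,m\rightharpoonup\mu,\qquad|\mu|\leq CL^2\sigma.
\]
Take $\varphi=\zeta^{(l)}$ in \eqref{Boch}. Since $\nabla\zeta^{(l)}\to0$ in $L^1$, we get
\begin{equation}\label{mass}
\mathsf q(\Omega)\leq C_h+\mu(X)<\infty.
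\end{equation}

\emph{Step 2}. We prove that $\mu=0$. Suppose not. By Egorov's theorem and the density theorems for Hausdorff measures \cite[2.10.19]{Fe}, there are a compact $F\subset\Sigma$ with $\sigma(F)>0$ and constants $c_0,r_0>0$ such that:
\begin{itemize}
\item one of $\pm\mu$ is at least $c_0\sigma$ on $F$;
\item $\sigma(B(y,r))\leq Cr^{n-2}$ for $y\in F$ and $r\leq r_0$;
\item the pointed Gromov--Hausdorff distance from $(X,r^{-1}d,y)$ to the class of metric cones tends to $0$ with $r$, uniformly for $y\in F$.
\end{itemize}
By the same density theorems, at $\sigma$-almost every $x\in F$,
\[
\mathsf q(B(x,r))+\sigma(B(x,r)\setminus F)=o(r^{n-2}),\qquad\limsup_{r\to0}r^{2-n}\sigma(F\cap B(x,r))>0.
\]
Choose such an $x$ at which the angle condition and Definition \ref{rough}(iii) hold, and $r_k\to0$ realizing the upper limit. Along a subsequence, the metrics $g_k=r_k^{-2}g$ converge in the dilated charts to a tangent cone $T$. The measures $r_k^{2-n}\sigma$ and $r_k^{2-n}\mu$ converge to non-zero measures $\sigma_\infty$ and $\mu_\infty$. Every point of $\supp\sigma_\infty$ is a limit of points of $F$, hence a vertex of $T$. Also $\sigma_\infty$ gives mass at most $C\rho^{n-2}$ to balls of radius $\rho$, so its support has positive $\Hs^{n-2}$ measure. By Lemma \ref{split} and the angle condition, $T=\R^{n-2}\times C_\alpha$ with $\alpha\leq2\pi$. We are in the setting of Section \ref{blowup}.

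Fix a compactly supported Lipschitz function $\phi$ on $T$ with $\int\phi\,d\mu_\infty\neq0$, and a small $\theta>0$. Choose $l_k$ growing fast. Then \eqref{pou} provides functions $\varphi_k$ as in Theorem \ref{rigid} with $|\varphi_k-\phi|\leq2\theta$. Finally choose $\eps_k$ very small and let $u_k=v_{L,\eps_k}/r_k$. This rescaling preserves $|V|$, multiplies $G$ by $r_k$, and multiplies $K$ and $Q$ by $r_k^2$. By the definitions of $\mathsf q$ and $\mu$, we can make these choices so that
\[
\zeta_kQ_k\to0\ \text{ in }L^1_\loc,\qquad\int\phi\,\nabla^2\zeta_k(\bar V_k,\bar V_k)\to\int\phi\,d\mu_\infty,
\]
and so that $\|V_k-\bar V_k\|_2$ and the remainder in \eqref{Boch} for $\varphi=\zeta_k\varphi_k$ tend to $0$. Then \eqref{Boch} gives
\[
\int\zeta_k\nabla^2\varphi_k(\bar V_k,\bar V_k)+2\int d\zeta_k(\bar V_k)\,d\varphi_k(\bar V_k)+\int\varphi_k\nabla^2\zeta_k(\bar V_k,\bar V_k)\to0.
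\]
The first integral tends to $0$ by Theorem \ref{rigid}, and the second by H\"older's inequality. The third is within $C\theta+o(1)$ of $\int\phi\,d\mu_\infty$, with $C$ independent of $\theta$. For $\theta$ small this is a contradiction.

\emph{Step 3}. We show that $|\nabla u|\in W^{1,2}(X)$. By \eqref{mass} and \eqref{Q}, we can choose $\eps=\eps(L)$ so that, for every compact $F\subset\Omega$,
\begin{equation}\label{final}
\limsup_{L\to\infty}\int_{F\cap\{f\leq L\}}|\nabla^2v|^2\leq C_h.
\end{equation}
We have $|\nabla v-V|\leq b(f)f/L$, so $\nabla v-V\to0$ in $L^1$. Test the difference of the equations for $v$ and $u$ with $\eta_i(v-u)$, where $\eta_i$ is as in \eqref{cap}. Since $\langle V,\nabla v-V\rangle\geq0$,
\[
\int\eta_i|V-\nabla u|^2\leq C_h\|\nabla\eta_i\|_2+\int\eta_i|\nabla u||\nabla v-V|.
\]
Letting $L\to\infty$ and then $i\to\infty$, we see that $\nabla v\to\nabla u$ in measure. Hence $\min(f,t)\to\min(|\nabla u|,t)$ in $L^2$ for every $t$. By \eqref{final} and lower semicontinuity, $\int_\Omega|\nabla|\nabla u||^2\leq C_h$.

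\emph{Step 4}. Write now $f=|\nabla u|$, and let $\varphi$ be as in \eqref{BE}. On $\Omega$,
\[
\dv(f\nabla f)\geq\langle\nabla u,\nabla\Delta u\rangle+Kf^2+(\Delta u)^2/n,
\]
and the right-hand side is integrable. We test with $\varphi\eta_i\beta(f/t)$ and integrate by parts. The term containing $\nabla\eta_i$ is at most $Ct\|\nabla f\|_2\|\nabla\eta_i\|_2$, and disappears as $i\to\infty$. The term containing $\beta'$ is at most $C\int_{\{f\geq t/2\}}|\nabla f|^2$, and disappears as $t\to\infty$. The remaining term is
\[
-\int f\beta(f/t)\langle\nabla f,\nabla\varphi\rangle=\int\Big(\int_0^fs\beta(s/t)\,ds\Big)\Delta\varphi\longrightarrow\frac12\int f^2\Delta\varphi.
\]
This proves \eqref{BE}.
\end{proof}

\section{Sharpness of the assumptions}\label{examples}

\subsection*{Angles larger than $2\pi$}
We recall the standard example. For $a>1$, let $X_a$ be the unit sphere of $\R^{n-1}\times C_{2\pi a}$. It is a rough space of constant curvature $1$ on its regular set. Its tangent spaces along $\Sigma=\s^{n-2}$ are cones of density $a$. In polar coordinates on $C_{2\pi a}$, the function $\rho^{1/a}\cos(\theta/a)$ is harmonic and homogeneous of degree $1/a$. Hence $\lambda_1(X_a)\leq a^{-1}(a^{-1}+n-1)<n$.

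\subsection*{Singular sets of infinite measure}
Let $n=2$ and write the metric of $X_a$ as $e^{2w_0}g_{\s^2}$. The function $w_0$ has logarithmic singularities at the two poles, and $1-\Delta w_0=e^{2w_0}$ elsewhere. Let $R_t$ be the rotations about an equatorial axis. Let $\varpi$ be the natural probability measure on a Cantor set $\Gamma\subset[0,\tau]$ whose intervals of generation $k$ have length $\tau e^{-k^2}$. The set $\Gamma$ has dimension zero, and the logarithmic potential of $\varpi$ is continuous. Therefore
\[
w=\int w_0\circ R_t^{-1}\,d\varpi(t)
\]
is continuous on $\s^2$, and smooth outside the union $\Sigma$ of two copies of $\Gamma$. Jensen's inequality gives $1-\Delta w\geq e^{2w}$ outside $\Sigma$, so $g=e^{2w}g_{\s^2}$ has curvature at least $1$ there. As $\tau\to0$ its area tends to $4\pi a$. Hersch's inequality \cite{He} then gives $\lambda_1\leq8\pi/\mathrm{Area}<2$ for $\tau$ small.

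For $n>2$ we take $n-2$ successive spherical suspensions of this surface. The cone over the result carries a homogeneous harmonic function of degree in $(0,1)$, so $\lambda_1<n$. The singular set has Hausdorff dimension $n-2$, the tangent spaces are Euclidean outside a sphere $\s^{n-3}$, and $\Ric\geq n-1$ on the regular set. All the assumptions of Theorem \ref{obata} hold, except for the finiteness of $\Hs^{n-2}(\Sigma)$.

\begin{thebibliography}{DKMO01}

\bibitem[AS26]{AS} G.~Antonelli and G.~Sz\'ekelyhidi, \emph{Removability of non-isolated singularities for Einstein metrics and RCD spaces}, arXiv:2609.01464.

\bibitem[BKMR21]{BKMR} J.~Bertrand, C.~Ketterer, I.~Mondello and T.~Richard, \emph{Stratified spaces and synthetic Ricci curvature bounds}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem[BM92]{BM} L.~Boccardo and F.~Murat, \emph{Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations}, Nonlinear Anal. \textbf{19} (1992).

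\bibitem[CC96]{CC} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem[CM18]{CM} A.~Cianchi and V.~Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. \textbf{229} (2018).

\bibitem[CM21]{CMi} F.~Cavalletti and E.~Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. \textbf{226} (2021).

\bibitem[CMS23]{CMS} F.~Cavalletti, A.~Mondino and D.~Semola, \emph{Quantitative Obata's theorem}, Anal. PDE \textbf{16} (2023).

\bibitem[CN13]{CN} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem[DG18]{DG} G.~De Philippis and N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. \textbf{5} (2018).

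\bibitem[DKMO01]{DKMO} A.~DeSimone, R.~V.~Kohn, S.~M\"uller and F.~Otto, \emph{A compactness result in the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{131} (2001).

\bibitem[EKS15]{EKS} M.~Erbar, K.~Kuwada and K.-T.~Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. \textbf{201} (2015).

\bibitem[Fed69]{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Her70]{He} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970).

\bibitem[HK00]{HK} P.~Haj\l asz and P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000).

\bibitem[Hon18]{Ho} S.~Honda, \emph{Bakry-\'Emery conditions on almost smooth metric measure spaces}, Anal. Geom. Metr. Spaces \textbf{6} (2018).

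\bibitem[HS25]{HS} S.~Honda and S.~Sun, \emph{From almost smooth spaces to RCD spaces}, arXiv:2502.20998.

\bibitem[Ket15]{Ke} C.~Ketterer, \emph{Obata's rigidity theorem for metric measure spaces}, Anal. Geom. Metr. Spaces \textbf{3} (2015).

\bibitem[LU68]{LU} O.~A.~Ladyzhenskaya and N.~N.~Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem[Mon15]{Mo} I.~Mondello, \emph{An Obata singular theorem for stratified spaces}, arXiv:1511.08093.

\bibitem[Raj12]{Ra} T.~Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations \textbf{44} (2012).

\end{thebibliography}

\end{document}
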